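# The nonabelian Fourier transform commutes with parahoric restriction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Lusztig's nonabelian Fourier transform lifts to every split adjoint simple $p$-adic group, and to $\mathrm{Sp}_{2n}$ and $\mathrm{SO}_{2n}$. On every parahoric subgroup it is induced by interchanging two commuting elements of the dual group. This proves the conjecture of Aubert, Ciubotaru and Romano for $\mathrm{Sp}_{2n}$, $F_4$ and $E_8$. It also gives a $p$-adic source of bipositive representations in Lusztig's sense.

## 1. Introduction

A family of unipotent characters of a split finite reductive group is indexed by the set $M(\Gamma)$ of classes of pairs $(x,\tau)$, where $\Gamma$ is a finite group, $x\in\Gamma$ and $\tau\in\operatorname{Irr}Z_\Gamma(x)$. For commuting $x,y$ put $[x,y]=\sum_\tau\tau(y)(x,\tau)$. Lusztig's Fourier transform [L1] is
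$$F[x,y]=[y,x].$$
For the groups $\Gamma$ that occur, its matrix is real and symmetric. An element $f$ is *bipositive* if $f$ and $Ff$ have nonnegative coefficients. In [L5] Lusztig constructs a basis of bipositive elements.

Let $\Delta$ be $-1$ on the Harish-Chandra series of the two cuspidal characters of $E_7$, and $+1$ on all other series. Put $\mathrm{FT}=\Delta F\Delta$. This is the normalization of [Ci]. It differs from $F$ only on the three exceptional families of $E_7$ and $E_8$.

Let $G$ be a split group over a $p$-adic field with residue field $\mathbb F_q$, and let $\hat G$ be its dual group. A *triple* $(u,s,h)$ consists of commuting elements of $\hat G$, with $u$ unipotent and $s,h$ compact semisimple. We take $s,h$ in the reductive part $\Gamma_u$ of $Z(u)$. The triple is *elliptic* if $Z_{\Gamma_u}(s,h)$ is finite.

The tempered unipotent representations of $G$ are the $\pi(u,s,\phi)$, where $\phi\in\operatorname{Irr}\pi_0Z(su)$ is trivial on $Z(\hat G)$. Put
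$$\Pi(u,s,h)=\sum_\phi\phi(h)\,\pi(u,s,\phi).$$
Using $\overline{\phi(h)}$ instead would not affect the theorem, since $F$ is real. For a parahoric subgroup $P$ with pro-unipotent radical $U_P$, let $R_P$ be the span of the unipotent characters of $P/U_P$.

**Theorem A.** *Let $G$ be split, and either adjoint simple, or $\mathrm{Sp}_{2n}$, or $\mathrm{SO}_{2n}$. For every parahoric subgroup $P$ and every triple,*
$$\mathrm{FT}\big(\Pi(u,s,h)^{U_P}\big)=\Pi(u,h,s)^{U_P}.$$

The Langlands parametrization involves choices of labels for cuspidal representations. They are fixed in §2.2 and §3.3.

**Previous results.** Mœglin and Waldspurger [MW], [W1] found this identity for $\mathrm{SO}_{2n+1}$ in their work on stability. Ciubotaru and Opdam [CO] treated $G_2$. Ciubotaru [Ci] proved it for adjoint exceptional groups when $P$ is hyperspecial, and raised the question for other $P$.

Aubert, Ciubotaru and Romano conjectured it in general, up to roots of unity, first for elliptic triples [ACR1] and then for all triples [ACR2]. The first paper proves it for $\mathrm{SL}_n$, $\mathrm{PGL}_n$ and $\mathrm{Sp}_4$. The second, from June 2026, treats groups of type $A$ and, under additional hypotheses, $G_2$.

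**What is new.** Theorem A is new for types $C_n$ ($n\ge3$) and $D_n$ ($n\geq 4$), and for general non-hyperspecial parahorics of $F_4,E_6,E_7,E_8$.

The conjectures of [ACR1], [ACR2] also involve pure inner twists and maximal compact subgroups that are not parahoric. Neither occurs for a simply connected group. So **both conjectures hold in full for $\mathrm{Sp}_{2n}$, $F_4$ and $E_8$**, and with the normalizations here every root of unity is $1$. We do not treat non-split inner twists, disconnected reductive quotients, or the remaining isogeny classes.

Write $\hat\pi$ for the Aubert–Zelevinsky dual of $\pi$, taken as an irreducible representation.

**Corollary B.** *Let $\Gamma$ be a finite subgroup of $\Gamma_u$. For every $P$, the map*
$$\mathbb C[M(\Gamma)]\to R_P,\qquad (s,\tau)\mapsto\sum_\phi[\phi|_{Z_\Gamma(s)}:\tau]\;\hat\pi(u,s,\phi)^{U_P}$$
*sends bipositive elements to bipositive elements. In particular, the Springer module $H^*(\mathcal B_u)^{\pi_0Z(u)}$ is bipositive for every $u$, and so is its restriction to the Weyl group of any $P/U_P$.*

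**Method.** For classical groups we write all parahoric restrictions as a product of vertex operators, one for each Jordan block of $u$. The Fourier transform permutes these operators. For exceptional groups we show that a failure of the identity would be an elliptic class function whose constituents have small $a$-invariant. Unitarity and Ciubotaru's hyperspecial theorem then reduce the problem to a few character values.

## 2. Standard inputs and reductions

### 2.1. The Langlands parametrization

Put $r_P(u,s,h)=\sum_\phi\phi(h)\,\hat\pi(u,s,\phi)^{U_P}$. We use two properties of Lusztig's construction; see [L4], [R1], [So1], [So2].

**(I)** The unipotent representations split into blocks, indexed by cuspidal unipotent characters $\sigma$ of parahoric quotients. Each block is governed by a Hecke algebra of an extended affine Weyl group $W_\sigma\ltimes X_\sigma$.

Let $\mathfrak c$ be the cuspidal support of $(u,\phi)$ in $Z(s)$. The pair $(s,\mathfrak c)$ determines a block and a $W_\sigma$-orbit of characters $\chi$ of $X_\sigma$. The stabilizer $W_\chi$ is the relative Weyl group of $\mathfrak c$. As $q\to1$, the module of $\hat\pi(u,s,\phi)$ deforms to
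$$\operatorname{Ind}_{W_\chi\ltimes X_\sigma}^{W_\sigma\ltimes X_\sigma}\big(\chi\otimes Q(u,\phi)\big).\tag{1}$$
Here $Q(u,\phi)$ is the multiplicity space of $\phi$ in the total stalk cohomology at $u$ of the perverse sheaf induced from $\mathfrak c$. It is the trivial character when $u$ is regular in a connected $Z(s)$.

The multiplicities in $\hat\pi^{U_P}$ are those in the restriction of (1) to the finite Coxeter group $W_{\sigma,P}$ of the Harish-Chandra series. The data for a Levi subgroup are obtained by restricting those for $G$.

**(II)** If a triple lies in a Levi subgroup $\hat L$, then $\Pi^G(u,s,h)$ is parabolically induced from $\Pi^L(u,s,h)$. Pullback along $G\to G_{\rm ad}$ sends $\Pi(u,s,h)$ to the combination attached to the image triple. Multiplying $s$ or $h$ by a central element does not change $r_P$.

### 2.2. Harish-Chandra functors

For exceptional groups and their parahoric quotients, let $T$ act on the series of $\sigma$ by its normalized Frobenius eigenvalue $\lambda_\sigma$. This is $1$ for the principal series, $-1$ for $B_2$ and $D_4$, a primitive cube root of unity for $E_6$, and $\pm i$ for $E_7$. Outside the exceptional families, $T[x,y]=[x,xy]$ [L1, 11.2].

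We label blocks so that $\lambda_\sigma=\phi(s)/\phi(1)$, as in [R1], [Ci]. For $E_7$ this may be taken as the definition of $\lambda_\sigma$, since exchanging the two series commutes with $F$. Thus
$$T\,r_P(u,s,h)=r_P(u,s,sh).$$

Let $\mathcal P$ be the span of the principal series. Then
$$FT^{-1}Fv=T^{-1}Fv\qquad(v\in\mathcal P).\tag{2}$$
Indeed, a principal series label $(x,\tau)$ has $\tau$ real and $\tau(x)=\tau(1)$. So $T^{-1}F(x,\tau)$ is a multiple of $\sum_y\tau(y)[y,y^{-1}x]$, and the substitution $y\mapsto y^{-1}x$ shows that this is $F$-fixed. In an exceptional family, $T^{-1}F\mathcal P$ is spanned by the $F$-fixed vectors $[1,1]$ and $[g_2,g_2]$.

**Lemma 1.** *$F$ commutes with Harish-Chandra induction and restriction.*

*Proof.* By adjointness either statement implies the other. Classical types are treated at the end of §3.1.

For a proper Levi subgroup of an exceptional group, $F$ commutes with induction on $\mathcal P$. This is because $F$ sends the character indexed by $E\in\operatorname{Irr}W$ to $\Delta R_E$ [L1, 4.23], and Deligne–Lusztig induction is transitive. It then commutes on $F\mathcal P$ because $F^2=1$, and on $T^{-1}F\mathcal P$ by (2).

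The Levi subgroup has only families with $\Gamma=S_1,S_2,S_3$, and the three subspaces span these. For $S_3$, for example, $F\mathcal P$ contains $(g_2,\epsilon)$ and $(g_3,\theta)+(g_3,\theta^2)$ modulo $\mathcal P$, and $T^{-1}$ separates the last two. ∎

### 2.3. Reductions

Alvis–Curtis duality commutes with $F$ by Lemma 1. It sends an irreducible $\rho$ to $\Delta\rho^*$ with $\rho^*$ irreducible, since only the $E_7$ cuspidals have odd rank. Also $\hat\pi^{U_P}=(\pi^{U_P})^*$. So Theorem A is equivalent to
$$F\,r_P(u,s,h)=r_P(u,h,s).\tag{3}$$

For $\mathrm{GL}_n$ and $\mathrm{PGL}_n$, we have $F=1$ and $r_P$ is independent of $(s,h)$, so (3) holds.

We argue by induction on rank. By (II), Mackey's formula and Lemma 1, it suffices to treat elliptic triples and maximal $P$. By (II), the adjoint groups of types $C$ and $D$ follow from $\mathrm{Sp}_{2n}$ and $\mathrm{SO}_{2n}$.

## 3. Classical groups

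Identify $\bigoplus_mR(B_m)$ with the ring $\Lambda[x,y]$ of symmetric functions in two alphabets. The character $(\alpha,\beta)$ corresponds to $s_\alpha(x)s_\beta(y)$. The trivial character is $(m,\emptyset)$, and we write $\delta=(\emptyset,m)$. We use plethystic notation, with $\Omega[x]=\sum_{n\geq0} h_n(x)$.

### 3.1. The finite Fourier transform

Let $\mathcal S=\bigoplus_{d\in\mathbb Z}\Lambda[x,y]e^d$, with $\deg e^d=d^2/4$. The vector $s_\alpha s_\beta e^d$ is the *ordered symbol* with rows
$$S_+=\{\alpha_i+a-i\}_{i\le a},\qquad S_-=\{\beta_i+b-i\}_{i\le b},\qquad a-b=d.$$

Let $z_1>\dots>z_r$ be the entries lying in only one row. Let $M$ be the set of $j$ for which $z_j$ lies in the row of sign $(-1)^j$. With the multiset of entries fixed, write the symbol as $[M]$ and define
$$\mathfrak F[M]=2^{-r/2}\sum_{M'\subset\{1,\dots,r\}}(-1)^{|M\cap M'|}[M'].$$
This operator preserves degree. Note that $|M|$ is even exactly when $d\equiv0,1\pmod4$.

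Put $p[M]=0$ if $|M|$ is odd. Otherwise let $p[M]$ be the unipotent character with that symbol, restricted from $\mathrm O$ to $\mathrm{SO}$ when $d$ is even. Lusztig's formulas [L1, 4.5, 4.6] say that
$$p\mathfrak F[M]=\begin{cases}Fp[M]&d\text{ even},\\2^{-1/2}Fp[M]&d\equiv1\pmod 4.\end{cases}\tag{4}$$
Moreover $p\mathfrak F[M]$ is unchanged when the two rows are exchanged.

Define operators
$$\psi_+(fe^d)=\Omega[x]f[x-1,y]e^{d+1},\qquad \psi_-(fe^d)=\Omega[y]f[x,y-1]e^{d-1},$$
$$D(fe^d)=f[x+1,y+1]e^d,\qquad \varepsilon(fe^d)=(-1)^{\lfloor d/2\rfloor}fe^d.$$
Infinite sums are read degree by degree. The $\psi_\pm$ are Bernstein's operators: $\psi_+$ replaces $s_\alpha$ by $\sum_{n\in\mathbb Z}s_{(n,\alpha)}$.

Let $v_\pm$ be a basis of $\mathbb C^2$. Define $\psi(v)$ linearly in $v$ by $\psi(v_\pm)=\psi_\pm\varepsilon$, and put $Hv_\pm=(v_+\pm v_-)/\sqrt2$.

**Lemma 2.** *On $\Lambda[x,y]e^d$ we have $\mathfrak F\psi(v)=(-1)^d\psi(Hv)\mathfrak F$. Also $\mathfrak F$ commutes with the power-sum operators $p_j^\perp(x)+p_j^\perp(y)$, and hence with $D$.*

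*Proof.* Take vectors $v_{n,\pm}$ for $n\ge0$, with $H$ acting on the second index. Represent a symbol with $l=a+b$ entries by the wedge of the $v_{n,+}$ ($n\in S_+$) in increasing order, followed by the $v_{n,-}$ ($n\in S_-$) in decreasing order.

Moving $z_j$ to the other row passes exactly the entries larger than $z_j$. This gives the sign $(-1)^{j-1}$. So $[M]$ is obtained from $[\emptyset]$ by replacing, for $j\in M$, the factor $v_+$ by $v_-$ if $j$ is odd, and $v_-$ by $-v_+$ if $j$ is even.

The matrix of $H$ in the basis $(v_-,-v_+)$ is the negative of its matrix in $(v_+,v_-)$. On a repeated entry, $H$ acts by $\det H=-1$. Hence
$$\mathfrak F=(-1)^{\lfloor l/2\rfloor}\textstyle\bigwedge^lH.$$

The operator $\psi_\pm$ inserts $\sum_nv_{n,\pm}$ between the two rows. Since $a=\lceil l/2\rceil+\lfloor d/2\rfloor$, the operator $\psi(v)$ is $(-1)^{\lceil l/2\rceil}$ times left multiplication by $\sum_nv_n$. This gives the first claim.

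By the Murnaghan–Nakayama rule, $p_j^\perp(x)+p_j^\perp(y)$ is the derivation $v_{n,\pm}\mapsto v_{n-j,\pm}$, where negative indices give zero. It commutes with $H$. ∎

This completes Lemma 1. Restriction to a maximal Levi subgroup is given by polynomials in these derivations, so (4) proves the claim on the image of $p$. In type $D$, a complement to that image is spanned by differences of degenerate characters. The operator $F$ fixes these and their restrictions.

### 3.2. Generalized Springer modules

Put $\kappa=0$ for $\mathrm O_N(\mathbb C)$ and $\kappa=\frac12$ for $\mathrm{Sp}_N(\mathbb C)$. Call odd parts *good* in the first case and even parts good in the second.

Let $u$ have Jordan blocks $\lambda_1\ge\dots\ge\lambda_l$, all good. If $\kappa=\frac12$, append zero parts so that $l$ is even. Let $g_j$ be $-1$ on the $j$-th block and $1$ elsewhere. For a character $\phi$ of the component group put
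$$\eta_j=(-1)^{j-1}\phi(g_j),\qquad k=\kappa+\sum_j\eta_j,\qquad n_j=\frac{\lambda_j-1}2-\eta_j\Big(\kappa+\sum_{i>j}\eta_i\Big).$$

In the generalized Springer correspondence [L2, §§11–13], $(u,\phi)$ has relative Weyl group $B_m$, where $N=2m+k^2-\kappa^2$. If $k<0$, we twist the action of $B_m$ by $\delta$. With this convention, the irreducible character attached to $(u,\phi)$ is
$$E(u,\phi)=\big((n_j)_{\eta_j=+},\ (n_j)_{\eta_j=-}\big).\tag{5}$$

For $k=0$, the correspondence for $\mathrm{SO}_N$ determines (5) only up to order. We check the order using the restriction theorem [L2, §8].

If $E(u',\phi')$ occurs in $E(u,\phi)|_{B_{m-1}}$, there is a $u$-stable isotropic line $\ell$ such that $u$ induces $u'$ on $\ell^\perp/\ell$, and $\phi,\phi'$ agree on the stabilizer of $\ell$ in $Z(u)$. If $\lambda_1\ge\lambda_2+2$, the largest block can be chosen to contain $\ell$ or to be orthogonal to it. Then $\phi'(g_1)=\phi(g_1)$.

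For very large $\lambda_1$, remove all boxes outside the long row. We reach the regular class, where $E$ is $1$ or $\delta$ according as $\phi(g_1)$ is $1$ or $-1$. This proves (5) for large $\lambda_1$. To descend from $\lambda_1+2$ to $\lambda_1$, remove a box from that row. The value at $g_1$ is preserved, and it distinguishes $\phi$ from $\phi\det$.

On $\mathcal V=\bigoplus_{k\in\kappa+\mathbb Z}\Lambda[x,y]e^k$, with $\deg e^k=k^2/2$, define
$$\Psi^+(fe^k)=\Omega[x]f[x-1,y+1]e^{k+1},\qquad\Psi^-(fe^k)=\Omega[y]f[x+1,y-1]e^{k-1}.$$
Let $\Psi^\pm_\lambda$ be the component raising degree by $\lambda/2$.

**Proposition 3.** *We have $Q(u,\phi)e^k=\Psi^{\eta_1}_{\lambda_1}\cdots\Psi^{\eta_l}_{\lambda_l}e^\kappa$. The right side vanishes for sign sequences that do not come from a character $\phi$.*

This is an operator form of raising-operator formulas of Waldspurger [W2] and La [La], based on Shoji's work [Sh]. We give a direct proof.

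*Proof.* The last assertion follows from $\Psi^\eta_\lambda\Psi^\eta_\lambda=0$ and $\Psi^+_0e^{1/2}=0$.

*Characterization of $Q$.* Let $c(\alpha,\beta)$ be the decreasing rearrangement of the numbers $\alpha_i+k-2i$ and $\beta_i-k-2i$, for $i\ge1$. By [L2, §11], it depends only on the corresponding unipotent class. For a class $\mu$ it is the sequence $(\mu_j-1)/2-j$, with the two terms of each pair of equal bad parts replaced by their mean. Zero parts are included.

Averaging rounds the partial sums down. Thus $\mu\mapsto c(\mu)$ is injective and preserves dominance order. Put $c=c(\lambda)$, and let $U$ be the span of the characters of $B_m$ whose sequence strictly dominates $c$.

Let $Q_t(u,\phi)$ be the graded module, with its top cohomology in degree zero. Let $\vartheta$ be the substitution $x\mapsto x-ty$, $y\mapsto y-tx$, which multiplies class functions by $\det(1-tw)$.

By [L3, 24.8], $Q_t(u,\phi)$ is $E(u,\phi)$ plus characters attached to strictly larger classes. Moreover, the $Q_t$ of different classes are orthogonal for $\langle\vartheta f,g\rangle$. For $k=0$, apply this to both forms of $\mathrm{SO}_N$ over $\mathbb F_q$.

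Hence $Q_t(u,\phi)$ lies in $E(u,\phi)+U[t]$ and is orthogonal to $U$. These properties characterize it, because the form is nondegenerate on $U$ at $t=0$.

Let $K_t$ be the product in the proposition, formed with $f[x-1,y+t]$ and $f[x+t,y-1]$ in place of $f[x-1,y+1]$ and $f[x+1,y-1]$. We check both properties for $K_t$. For an integer vector $\gamma$, let $s_\gamma$ be the product of the Jacobi–Trudi determinants of its two subsequences $\eta_j=\pm$.

*Triangularity.* The definition gives
$$K_t=\prod_{i<j,\ \eta_i\ne\eta_j}(1-tR_{ij})^{-1}s_n,$$
where $R_{ij}$ adds $\mathbf e_i-\mathbf e_j$ to the index. A nontrivial product of the $R_{ij}$ weakly increases all partial sums and strictly increases one. Straightening cannot decrease the partial sums in either row. So $K_t\in E(u,\phi)+U[t]$.

*Orthogonality.* Conjugation by $\vartheta$ turns the two operators into $\Omega[-ty]\psi_+$ and $\Omega[-tx]\psi_-$. Extend $\eta$ to index all entries of $c$, and put $n_j=0$ for $j>l$. By Pieri's rule, $\vartheta K_t$ involves only $s_\gamma$ with $\gamma=n+\sum(\mathbf e_j-\mathbf e_i)$, summed over distinct pairs $i<j$ in opposite rows.

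Let $\rho_j$ be minus the position of $j$ in its row. Straightening sorts $\gamma+\rho$ in each row. So the sequence of the resulting character is a rearrangement of $c+(\gamma-n)+(w\rho-\rho)$, for a permutation $w$ preserving the rows. Here $w\rho-\rho$ is a sum of $\mathbf e_j-\mathbf e_i$ over distinct pairs $i<j$ in the same row.

For $r\le l$, the entries in positions $j_1<\dots<j_r$ therefore have sum at most
$$\sum_{i\le r}(c_{j_i}+j_i-i)\le\sum_{i\le r}c_i,$$
because $c_j+j\le c_i+i$ for $i\le\min(j,l)$. For $r\ge l$ the partial sums of $c$ are already the largest possible. So no character in $U$ occurs in $\vartheta K_t$.

Thus $K_t=Q_t(u,\phi)$. Set $t=1$. ∎

### 3.3. Parahoric restriction

Let $G$ be $\mathrm{Sp}_{2n}$, $\mathrm{SO}_{2n}$ or $\mathrm{SO}_{2n+1}$, and let $(u,s,h)$ be elliptic. Then $s^2=h^2=1$ and all blocks of $u$ are good.

Let $u_\pm$ be the restrictions of $u$ to the eigenspaces of $s$. Let $\phi=\phi_+\otimes\phi_-$ be a character of the component group in the full isometry group, with invariants $k_\pm$. Put
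$$d_1=k_++k_-,\qquad d_2=k_+-k_-.$$

Here (I) reads as follows. The block is that of the pair of cuspidal symbols of defects $|d_1|,|d_2|$. For $\mathrm{Sp}_{2n}$, this specifies our choice between blocks conjugate under $\mathrm{GSp}_{2n}$. The Hecke algebra is of type $\tilde C_m$, with end parameters $q^{|d_1|},q^{|d_2|}$. For $\mathrm{SO}_{2n}$ we obtain the representations by restriction from $\mathrm O_{2n}$.

The module (1) of $D_\infty\wr S_m$ is induced from $Q(u_+,\phi_+)\boxtimes Q(u_-,\phi_-)$. If $w$ denotes a sign change, the two generators of $D_\infty$ act as $(w,w)$ on the first factor and as $(w,-w)$ on the second. The $i$-th generator is negated when $d_i<0$, in agreement with the convention for ordered symbols.

Restriction to the subgroups $B_a\times B_{m-a}$ is therefore the degree-preserving map $\varrho:\mathcal V\otimes\mathcal V\to\mathcal S\otimes\mathcal S$ given by
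$$x_+\mapsto x_1+x_2,\quad y_+\mapsto y_1+y_2,\quad x_-\mapsto x_1+y_2,\quad y_-\mapsto y_1+x_2,$$
and $e^{k_+}\otimes e^{k_-}\mapsto e^{d_1}\otimes e^{d_2}$. Put
$$R(u,s,h)=\sum_\phi\phi(h)\,\varrho\big(Q(u_+,\phi_+)e^{k_+}\otimes Q(u_-,\phi_-)e^{k_-}\big).$$

Then $(p\otimes p)R$ is the collection of the $r_P(u,s,h)$ for parahorics whose quotient is a product of two classical groups. For $\mathrm{SO}_{2n}$ it is twice that collection. These parahorics include all maximal ones up to conjugacy. Indeed, for orthogonal $G$, $p\otimes p$ kills exactly the $\phi$ with $\phi(-1)=-1$. For $\mathrm{Sp}_{2n}$ it keeps exactly one of $\phi$ and $\phi\det$.

Comparing substitutions gives
$$\varrho(\Psi^\eta\otimes1)=(\psi_\eta D\otimes\psi_\eta)\varrho,\qquad\varrho(1\otimes\Psi^\eta)=(\psi_\eta D\otimes\psi_{-\eta})\varrho.\tag{6}$$
For example, $\psi_+D\otimes\psi_+$ adds $1$ to $y_1$ and subtracts $1$ from $x_2$. This shifts $(x_+,y_+,x_-,y_-)$ by $(-1,1,0,0)$.

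List all the blocks of $u$ as $\lambda_1\ge\dots\ge\lambda_l$, with $s=(-1)^{\xi_j}$ and $h=(-1)^{\zeta_j}$ on block $j$. If $\kappa=\frac12$, add zero blocks so that each of the four types $(\xi,\zeta)$ occurs an even number of times. Then $\sum\xi_j$ and $\sum\zeta_j$ are even. For $\kappa=0$ this holds because $\det s=\det h=1$.

Put $X(v\otimes v')=\psi(v)D\otimes\psi(v')$, and let $X_\lambda$ be its component of degree $\lambda/2$. Define
$$\mu(0,\zeta)=v_+\otimes v_++(-1)^\zeta v_-\otimes v_-,\qquad\mu(1,\zeta)=v_+\otimes v_-+(-1)^\zeta v_-\otimes v_+.$$

**Theorem 4.** *We have*
$$R(u,s,h)=(-1)^{\omega(\xi,\zeta)}X_{\lambda_1}(\mu(\xi_1,\zeta_1))\cdots X_{\lambda_l}(\mu(\xi_l,\zeta_l))\,(e^{2\kappa}\otimes e^0),$$
*where $\omega(\xi,\zeta)=\sum_{i<j}(2\kappa+\xi_j+\zeta_j+\xi_j\zeta_j+\xi_i\zeta_j)$.*

*Proof.* Sum Proposition 3 over all signs $\eta$, with weight $\phi(h)$. Block $j$ contributes $\Psi^+_{\lambda_j}+(-1)^{\zeta_j}\Psi^-_{\lambda_j}$ on the appropriate tensor factor. If $\zeta_j=1$, it also contributes a sign for each earlier block in the same eigenspace of $s$. These signs have total exponent $\sum_{i<j}(1+\xi_i+\xi_j)\zeta_j$.

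Now apply (6). The factor $\varepsilon\otimes\varepsilon$ in $X$ is $(-1)^{k_-}$ if $\kappa=0$, and $(-1)^{k_+-1/2}$ if $\kappa=\frac12$. These factors have total exponent $\sum_{i<j}(2\kappa+\xi_j)$. ∎

*Proof of (3) for classical groups.* By Lemma 2,
$$(\mathfrak F\otimes\mathfrak F)X(\mu)=(-1)^{2\kappa}X((H\otimes H)\mu)(\mathfrak F\otimes\mathfrak F).$$
A direct calculation gives $(H\otimes H)\mu(\xi,\zeta)=(-1)^{\xi\zeta}\mu(\zeta,\xi)$. The signs cancel, because $2\kappa l$ is even and
$$\omega(\xi,\zeta)+\omega(\zeta,\xi)+\sum_j\xi_j\zeta_j\equiv\Big(\sum_j\xi_j\Big)\Big(\sum_j\zeta_j\Big)\equiv0\pmod2.$$

For $\kappa=0$ we obtain $(\mathfrak F\otimes\mathfrak F)R(u,s,h)=R(u,h,s)$. Apply $p\otimes p$ and (4). For $\mathrm{SO}_{2n}$ this is (3).

For $\mathrm{Sp}_{2n}$, the vector $R$ is the sum of its part with $d_1\equiv d_2\equiv1\pmod4$ and the image of that part under exchanging rows in both factors. The resulting factor $2$ cancels the two factors $2^{-1/2}$ in (4).

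For $\kappa=\frac12$ we have $\mathfrak Fe^1=2^{-1/2}(e^1+e^{-1})$. Hence
$$(\mathfrak F\otimes\mathfrak F)R(u,s,h)=2^{-1/2}\big(R(u,h,s)+R'\big).$$
In all terms $d_1$ is odd. We have $d_1-d_2\equiv1\pmod4$ in $R$, and $d_1-d_2\equiv3$ in $R'$. So $p\otimes p$ kills $R'$, and (4) gives (3). ∎

## 4. Exceptional groups

Let $G$ be adjoint exceptional, and assume (3) in smaller rank. We use Ciubotaru's theorem [Ci, Theorem 1.4]: *identity (3) holds for elliptic triples when $P$ is hyperspecial.*

### 4.1. Two constraints

**Lemma 5.** *Identity (3) holds for non-maximal $P$.*

*Proof.* Choose a proper Levi subgroup $L$ such that $P\cap L$ has the same reductive quotient as $P$. Let $Y$ be the variety of conjugates of a parabolic subgroup with Levi factor $\hat L$. At a point of $Y$ fixed by a triple, the triple has an image $(\bar u,\bar s,\bar h)$ in $\hat L$, defined up to conjugacy. We claim that
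$$r^G_P(u,s,h)=\int_{Y^{u,s,h}}r^L_{P\cap L}(\bar u,\bar s,\bar h),\tag{7}$$
where integration is with respect to Euler characteristic.

Restrict (1) to the affine Weyl group of the block of $L$. The terms in Mackey's formula correspond to the components of $Y^s$, each with a class of cuspidal data in $Z_{\hat L}(\bar s)$ conjugate to $\mathfrak c$. Each term is induced from the restriction of $Q$ to the relative Weyl group in $Z_{\hat L}(\bar s)$.

Each component is a partial flag variety of $Z(s)$. By transitivity of induction, the sheaf defining $Q$ is induced from the corresponding sheaf on $Z_{\hat L}(\bar s)$, equivariantly for the smaller Weyl group. Its stalk at $u$ is the cohomology of the $u$-fixed part of the component, with coefficients in that sheaf. The Lefschetz formula for $h$ now gives (7).

The variety in (7) is symmetric in $s$ and $h$. By (II) and induction, (3) holds for the integrand. ∎

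Put $b(u)=\dim\mathcal B_u$, and let $a(\rho)$ be Lusztig's $a$-invariant. It is constant on families.

**Lemma 6.** *If $\rho$ occurs in $\hat\pi(u,s,\phi)^{U_P}$, then $a(\rho)\le b(u)$.*

*Proof.* The multiplicities do not depend on $q$, so we may let $q\to\infty$. The representation $\pi(u,s,\phi)$ is a summand of one induced from a discrete series. Every member of the corresponding component $\mathcal O$ of the tempered dual contains $\rho^*$. The Plancherel formula gives
$$\mu_{\rm Pl}(\mathcal O)\le\dim\rho^*/\operatorname{vol}(P)\asymp q^{N-a(\rho)}.$$
Here $N$ is the number of positive roots, and a hyperspecial subgroup has volume $\asymp1$.

By [FOS], the density on $\mathcal O$ is a positive constant, independent of $q$, times the absolute value of the adjoint $\gamma$-factor at $0$. An $\mathrm{SL}_2$-summand of dimension $j+1$ with Frobenius eigenvalue $z$ contributes
$$q^{j/2}\,|1-zq^{-j/2}|\,/\,|1-\bar zq^{-1-j/2}|.$$
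For $j=0$ the numerator is independent of $q$ and nonzero almost everywhere. Hence $\mu_{\rm Pl}(\mathcal O)\asymp q^{\sum j/2}=q^{N-b(u)}$. Compare exponents. ∎

### 4.2. The defect space

Let $K$ run over the maximal parahorics containing a fixed Iwahori subgroup. Call $f\in R_K$ *elliptic* if all its proper Harish-Chandra restrictions vanish. In the series of $\sigma$, this means that $f$ is supported on the elliptic classes of $W_{\sigma,K}$. The *level* of $f\in\bigoplus_KR_K$ is the largest $a$-invariant of a constituent.

Let $e(u,s,h)$ be the orthogonal projection of $(r_K(u,s,h))_K$ to the elliptic elements. By (I) and the triangularity of the $Q(u,\phi)$, these vectors span the space $\mathcal E$ of elliptic elements invariant under the stabilizer of the alcove in $G$.

The inner product on $\mathcal E$ is the Euler–Poincaré pairing summed over weakly unramified twists [SS], [R2]. The isometry theorem [ACR1, Theorem 1.1] therefore gives three facts.

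- The vector $e(u,s,h)$ vanishes for non-elliptic triples.
- Vectors with non-conjugate $u$ are orthogonal.
- For elliptic triples, with $Z=Z(\hat G)$,
$$\langle e(u,s,h),e(u,s',h')\rangle=|Z|^{-1}\#\{(g,z,z')\in\Gamma_u\times Z^2:\ g(s,h)g^{-1}=(zs',z'h')\}.$$

So the free group on two letters $F,T$ has two unitary actions on $\mathcal E$. The first, $g\mapsto g_A$, uses the operators $F,T$ on the $R_K$. The second, $g\mapsto g_B$, permutes the vectors $e(u,s,h)$ by the moves $(s,h)\mapsto(h,s)$ and $(s,h)\mapsto(s,sh)$. We have $T_A=T_B$.

Identity (2) also holds for the second action, with the same proof. Indeed, an Iwahori-spherical $\phi$ factors through a component group in the adjoint group of $Z(s)$. So it is real, and $\phi(s)=\phi(1)$.

For an elliptic triple and any word $g$, the difference
$$\big(g_A\,r_K(u,s,h)-r_K(u,g(s,h))\big)_K\tag{8}$$
is elliptic by Lemmas 1 and 5. It therefore equals $(g_A-g_B)e(u,s,h)$. It has level at most $b(u)$ by Lemma 6, and it vanishes at hyperspecial $K$ by Ciubotaru's theorem.

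It remains to prove that
$$\mathcal D=\sum_g(g_A-g_B)\mathcal E$$
is zero. By unitarity, $\mathcal D^\perp=\{v:g_Av=g_Bv\text{ for all }g\}$. So $\mathcal D^\perp$ and $\mathcal D$ are stable under both actions.

The space $\mathcal D$ is supported on non-hyperspecial $K$. There the eigenvalues of $T$ separate the blocks, so $\mathcal D=\bigoplus_\sigma\mathcal D_\sigma$.

It suffices to show that $\mathcal D_\sigma=0$ for non-principal $\sigma$. For then $T=1$ on $\mathcal D$, and (2) gives $F_A=F_B=1$ on $\mathcal D$. Thus $\mathcal D\subset\mathcal D^\perp$.

**Lemma 7.** *Suppose that no non-principal $\mathcal D_\sigma$ contains a nonzero element of level at most $n$. Then every non-principal $\mathcal D_\sigma$ is orthogonal to all modules (1) with $b(u)\le n$.*

*Proof.* Let $\mathcal M\subset\mathcal D$ be the subspace of elements of level at most $n$. It is stable under the first action, and by hypothesis it lies in the principal series.

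Let $v\in\mathcal E$ be the projection of a non-principal module (1) with $b(u)\le n$. Then $v\perp\mathcal M$, so $g_Av\perp\mathcal M$. By (8), $g_Av-g_Bv\in\mathcal M$. Hence
$$\|g_Bv\|^2=\|g_Av\|^2+\|g_Av-g_Bv\|^2.$$
Unitarity forces $g_Av=g_Bv$, so $v\in\mathcal D^\perp$. ∎

### 4.3. The remaining blocks

For $G_2$ and $E_6$, all non-hyperspecial $K$ have type $A$, so there is nothing more to prove.

The table lists the remaining pairs $(\sigma,K)$, with $\sigma$ non-principal and $K$ non-hyperspecial. For each we choose characters of $W_{\sigma,K}$ that restrict to a basis of the functions on elliptic classes. We take products of the following:

- the sign character for type $A$;
- all characters $(\emptyset,\beta)$ for $B_2$ and $B_4$;
- $\mathrm{sgn}$, $\mathrm{sgn}\otimes\delta$ and $\mathrm{sgn}\otimes\mathrm{refl}$ for $B_3$.

The last column gives the $a$-invariants of the corresponding unipotent characters [Ca, §§13.8–13.9]. An elliptic function of level at most $n$ is orthogonal to those with $a>n$.

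| $G$ | $\sigma$ | $K$ | $W_{\sigma,K}$ | $a$ |
|---|---|---|---|---|
| $F_4$ | $B_2$ | $B_4$ | $B_2$ | 6, 9 |
| | | $C_3A_1$ | $A_1A_1$ | 5 |
| $E_7$ | $D_4$ | $D_6A_1$ (two conjugate vertices) | $B_2A_1$ | 11, 14 |
| $E_8$ | $E_6[\theta^{\pm1}]$ | $E_6A_2$ | $A_2$ | 10 |
| | | $E_7A_1$ | $A_1A_1$ | 17 |
| | $E_7[\pm i]$ | $E_7A_1$ | $A_1$ | 12 |
| | $D_4$ | $D_5A_3$ | $A_1A_3$ | 13 |
| | | $D_8$ | $B_4$ | 13, 18, 21, 24, 31 |
| | | $E_6A_2$ | $A_2A_2$ | 18 |
| | | $E_7A_1$ | $B_3A_1$ | 17, 26, 31 |

We use [Som] for the classes in $\hat G$ of unipotent elements of $Z(s)$, and [L2], [Sp] for the generalized Springer correspondence. When $u$ is regular in $Z(s)$, the module (1) is $\operatorname{Ind}\chi$.

**Type $F_4$.** Lemma 7 applies with $n=4$. Every elliptic triple has $b(u)\le4$ [Ci, Table 2]. So $\mathcal D_\sigma=0$.

**Type $E_7$.** Lemma 7 applies with $n=10$. Here $W_\sigma=B_3$. Take $u$ regular in each of the following centralizers.

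- For $Z(s)=D_6A_1$, the class is $E_7(a_3)$ and $b=3$. The module is trivial on finite parabolic subgroups.
- For $Z(s)=A_7$, the class is $E_6(a_1)$, $b=4$ and $W_\chi=A_3$. On the affine Coxeter group $\tilde C_3$, the module is the sum of the two linear characters that are $-1$ on exactly one end node and $1$ elsewhere.

On the two elliptic classes of $B_2A_1$, these modules have values $(1,1)$ and $(-2,0)$. These vectors are independent, so $\mathcal D_\sigma=0$.

**Type $E_8$, the $E_6$ blocks.** Lemma 7 applies with $n=9$. Here $W_\sigma=G_2$. Again take $u$ regular.

- For $Z(s)=E_6A_2$, the class is $E_8(b_5)$ and $b=7$. The module is trivial.
- For $Z(s)=A_8$, the class is $E_8(a_6)$, $b=8$, $W_\chi=A_2$ and $\chi^3=1$.

The second character vanishes on the Coxeter class of $A_1A_1$, whose linear part $-1$ is not in $W_\chi$. On the Coxeter class of $A_2$ its value is $z+z^{-1}$ with $z^3=1$, which is nonzero. The two characters are therefore independent on these classes, and $\mathcal D_\sigma=0$.

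**Type $E_8$, the $E_7$ blocks.** Now Lemma 7 applies with $n=11$. The regular class of $Z(s)=A_7A_1$ is $E_6(a_1)+A_1$, with $b=11$. Since $W_\chi=W_\sigma=A_1$, its module is one-dimensional. It is nonzero on the single elliptic class in the table, so $\mathcal D_\sigma=0$.

**Type $E_8$, the $D_4$ block.** Now Lemma 7 applies with $n=12$. Here $W_\sigma=F_4$, with Hecke parameters $q^4,q^4,q,q$.

By the table, an element of $\mathcal D_\sigma$ of level at most $16$ has the form $c_1f_1+c_2f_2$. Here $f_1$ is supported on the Coxeter class of $A_1A_3$. The function $f_2$ is elliptic on $B_4$ and orthogonal to $(\emptyset,\beta)$ for $\beta\ne(4)$. Restriction to elliptic classes is the substitution $x=-y$, so we may normalize $\langle g,f_2\rangle=g[-1,1]$.

Take $Z(s)=E_7A_1$, so that $\chi=1$. The trivial character of $F_4$ has $b=3$. Let $\nu$ be the linear character that is $1$ on the nodes of parameter $q^4$ and $-1$ on those of parameter $q$. It corresponds to $E_7(a_3)\times\text{regular}$, which lies in the class $D_7(a_1)$ and has $b=9$. By triangularity, $\nu$ is a combination of modules (1) with $b\le9$.

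So $\mathcal D_\sigma$ is orthogonal to $1$ and to $\nu$. On $B_4$ these characters are $((4),\emptyset)$ and $((1^4),\emptyset)$, and
$$\langle1,f_2\rangle=s_{(4)}[-1]=0,\qquad\langle\nu,f_2\rangle=s_{(1^4)}[-1]=1.$$
Since $\langle1,f_1\rangle\ne0$, we get $c_1=c_2=0$. Hence Lemma 7 applies with $n=16$.

By [Ci, Table 5], the elliptic pairs $(s,h)$ with $b(u)>16$ are as follows: one for $A_4+A_2$, one for $D_4(a_1)+A_2$, and three for $A_4+2A_1$. The operator $T$ permutes the pairs for each $u$. So they contribute at most a line to its $(-1)$-eigenspace, and $\mathcal D_\sigma$ lies in that line.

Take $Z(s)=D_5A_3$ and $u=(5,3,1,1)\times\text{regular}$, which lies in $A_4+2A_1$. By Proposition 3, the signs $\eta=(+,+,+,-)$ give a linear character $Q$ of $W_\chi=B_3A_1$. The module (1) then has trace $\pm12$ on the central elliptic element $-1\in W(F_4)$.

Its projection therefore spans the line and has a nonzero hyperspecial component. Since $\mathcal D$ vanishes at hyperspecial $K$, we conclude that $\mathcal D_\sigma=0$.

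Thus $\mathcal D=0$. Taking $g=F$ in (8) completes the proof of Theorem A. ∎

## 5. Proof of Corollary B

The map in the corollary has nonnegative matrix entries and sends $[s,h]$ to $r_P(u,s,h)$. By (3) it intertwines the two Fourier transforms, so it preserves bipositivity.

Now choose $\Gamma$ meeting every component of $\Gamma_u$. The bipositive element $(1,1)$ is sent to $\hat\pi(u,1,1)^{U_P}$. By (1), this is the restriction of $H^*(\mathcal B_u)^{\pi_0Z(u)}$ to the Weyl group of $P/U_P$. ∎

## References

- [ACR1] A.-M. Aubert, D. Ciubotaru, B. Romano, *A nonabelian Fourier transform for tempered unipotent representations*, arXiv:2106.13969.
- [ACR2] A.-M. Aubert, D. Ciubotaru, B. Romano, *A nonabelian Fourier transform for tempered unipotent representations, II*, arXiv:2606.14485.
- [Ca] R. Carter, *Finite groups of Lie type*, Wiley, 1985.
- [Ci] D. Ciubotaru, *The nonabelian Fourier transform for elliptic unipotent representations of exceptional $p$-adic groups*, arXiv:2006.13540.
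- [CO] D. Ciubotaru, E. Opdam, *On the elliptic nonabelian Fourier transform for unipotent representations of $p$-adic groups*, arXiv:1604.00604.
- [FOS] Y. Feng, E. Opdam, M. Solleveld, *On formal degrees of unipotent representations*, arXiv:1910.07198.
- [La] R. La, *Maximality properties of generalised Springer representations of $\mathrm{SO}(N,\mathbb C)$*, arXiv:2208.10633.
- [L1] G. Lusztig, *Characters of reductive groups over a finite field*, Princeton, 1984.
- [L2] G. Lusztig, *Intersection cohomology complexes on a reductive group*, Invent. Math. 75 (1984).
- [L3] G. Lusztig, *Character sheaves V*, Adv. Math. 61 (1986).
- [L4] G. Lusztig, *Classification of unipotent representations of simple $p$-adic groups*, IMRN (1995).
- [L5] G. Lusztig, *The Grothendieck group of unipotent representations: a new basis*, Represent. Theory 24 (2020).
- [MW] C. Mœglin, J.-L. Waldspurger, *Paquets stables de représentations tempérées et de réduction unipotente pour $\mathrm{SO}(2n+1)$*, Invent. Math. 152 (2003).
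- [R1] M. Reeder, *Formal degrees and $L$-packets of unipotent discrete series representations of exceptional $p$-adic groups*, J. reine angew. Math. 520 (2000).
- [R2] M. Reeder, *Euler–Poincaré pairings and elliptic representations of Weyl groups and $p$-adic groups*, Compositio Math. 129 (2001).
- [SS] P. Schneider, U. Stuhler, *Representation theory and sheaves on the Bruhat–Tits building*, Publ. Math. IHÉS 85 (1997).
- [Sh] T. Shoji, *Green functions associated to complex reflection groups*, J. Algebra 245 (2001).
- [So1] M. Solleveld, *A local Langlands correspondence for unipotent representations*, Amer. J. Math. 145 (2023).
- [So2] M. Solleveld, *Langlands parameters, functoriality and Hecke algebras*, Pacific J. Math. 304 (2020).
- [Som] E. Sommers, *A generalization of the Bala–Carter theorem for nilpotent orbits*, IMRN (1998).
- [Sp] N. Spaltenstein, *On the generalized Springer correspondence for exceptional groups*, Adv. Stud. Pure Math. 6 (1985).
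- [W1] J.-L. Waldspurger, *Représentations de réduction unipotente pour $\mathrm{SO}(2n+1)$, I: une involution*, J. Lie Theory 28 (2018).
- [W2] J.-L. Waldspurger, *Propriétés de maximalité concernant une représentation définie par Lusztig*, preprint, 2017.
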